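\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\adj}{\operatorname{adj}}

\title{Planar Perfect Matching in $\NC^2$ Beyond Bipartite Graphs:\\
From Kasteleyn Kernels to Maximum Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the parallel complexity of constructing a perfect matching in a planar graph. Counting these matchings has been in $\NC^2$ for decades, and so has constructing one when the graph is bipartite. For arbitrary planar graphs, however, the known deterministic algorithms recompute determinants in at least logarithmically many successive phases. We close this gap. A perfect matching of any planar graph can be found deterministically with two rounds of determinant computations, and a minimum-cost one, for unary costs, with three. All other steps run in logarithmic space, so both problems are in $\NC^2$. The same follows for planar $T$-joins and maximum cuts with unary weights. The algorithm reads a complete system of Edmonds' blossoms off a single kernel vector of a Kasteleyn matrix.
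\end{abstract}

\section{Introduction}

Perfect matching has been a test case for efficient computation since the 1960s, when Edmonds \cite{Edm} showed how to find one by shrinking odd cycles, called \emph{blossoms}. In the same decade, Kasteleyn \cite{Kas} expressed the number of perfect matchings of a planar graph through a determinant. Once determinants were known to be computable in depth $O(\log^2 n)$ \cite{Csa,Ber}, they became the main tool of parallel matching algorithms. They gave randomized algorithms for all graphs \cite{KUW,MVV}, and deterministic counting in $\NC^2$ for planar graphs \cite{Vaz}.

Sequentially, counting yields construction at once: one fixes edges one at a time and recounts. In parallel this reduction is useless, and constructing a planar perfect matching has turned out to be more difficult than counting all of them.

\textbf{Planar matching: motivation and challenges.}
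For \emph{bipartite} planar graphs, construction is in $\NC^2$. Miller and Naor \cite{MN} reduce it to shortest paths in the dual graph, and Datta, Kulkarni and Roy \cite{DKR} compute small weights that isolate one matching. Both methods use the bipartition to direct the edges, and neither handles odd cycles.

The non-bipartite case was placed in $\NC$ about thirty years after counting, by Anari and Vazirani \cite{AV} and by Sankowski \cite{San}. Their algorithms work in phases. A phase uses determinants to expose new tight odd sets, or blossoms, and then deletes or contracts part of the graph. The next phase needs fresh determinants. There are at least logarithmically many phases, which leads to depth bounds $O(\log^c n)$ with $c\ge3$. This leaves the following question.

\begin{quote}
\emph{Can a perfect matching of an arbitrary planar graph be constructed deterministically in $\NC^2$, that is, within the depth needed to count perfect matchings?}
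\end{quote}

\textbf{Main Contributions and Techniques.}
We show that it can. An algorithm with a constant number of determinant rounds has to meet three requirements: (a) it must find all blossoms at once, although they can be nested to linear depth, (b) it must avoid cancellations in signed sums of matchings without using randomness, and (c) it must expand the nested blossoms into a matching in parallel.

Our framework (Section~\ref{sec:frame}) treats planar \emph{factor-critical} graphs, in which deleting any one vertex leaves a graph with a perfect matching. Such a graph has odd order, so its skew-symmetric Kasteleyn matrix $K$ has a kernel vector $\psi$. The numbers $\psi_uK_{uv}\psi_v$ form a circulation, and by planarity they are the differences of a height function on the faces. Assign every edge to the higher of its two faces. Kasteleyn's parity condition then says that every bounded face receives an odd number of edges. We prove that these edge sets, taken from the highest face to the lowest, form a valid sequence of blossoms (Lemma~\ref{lem:faces}). This settles (a).

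For (b), we need $\psi$ to have no zero entry. We give an explicit one-parameter family of weights, each of degree at most two in the parameter, that contains a good member (Lemma~\ref{lem:weights}). For (c), the blossoms can be expanded in logarithmic space (Lemma~\ref{lem:expand}).

One more determinant round extends the framework to \emph{perfect matchings} in all planar graphs (Theorem~\ref{thm:pm}). A third round gives \emph{minimum-cost perfect matchings} for unary costs (Theorem~\ref{thm:cost}), and with them \emph{$T$-joins} and \emph{maximum cuts} (Corollary~\ref{cor:cut}). Table~\ref{tab} compares these results with earlier ones.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|llcc|}
\hline
\textbf{Algorithm} & \textbf{Graphs} & \textbf{Task} & \textbf{Deterministic} & \textbf{Depth}\\
\hline
\cite{Kas,Csa,Vaz} & planar & count & yes & $O(\log^2 n)$\\
\cite{MVV} & all & construct & no & $O(\log^2 n)$\\
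\cite{MN,DKR} & bipartite planar & construct & yes & $O(\log^2 n)$\\
\hline
\cite{AV,San} & planar & construct, minimum cost & yes & $O(\log^c n)$, $c\ge3$\\
\textbf{This paper} & planar & construct, minimum cost & yes & $O(\log^2 n)$\\
\hline
\end{tabular}
\caption{Parallel algorithms for perfect matchings with polynomially many processors. Costs are given in unary.}
\label{tab}
\end{table}

\begin{remark}
\emph{The minimum-cost problem is $\NL$-hard (Proposition~\ref{prop:hard}). A depth bound of $o(\log^2 n)$ for it would therefore improve on the best known depth for directed reachability.}
\end{remark}

\begin{remark}
\emph{The proof also gives a structural statement: a connected plane graph is factor-critical if and only if it has a strongly connected Kasteleyn orientation (Corollary~\ref{cor:char}).}
\end{remark}

Appendix~\ref{app:related} discusses earlier work and the origin of the tools we use. The proofs are in Appendices~\ref{app:frame}--\ref{app:cost}.

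\section{Preliminaries}

\paragraph{Matchings.}
Input graphs are simple and have $n$ vertices. Costs are integers of either sign, written in unary. A graph $H$ is \emph{factor-critical} if $H-v$ has a perfect matching for every vertex $v$. Such a graph is connected and has odd order. A connected graph with at least one edge is \emph{matching covered} if each of its edges lies in a perfect matching. We write $H/F$ for the multigraph obtained by contracting the edge set $F$.

\paragraph{Determinant rounds.}
A \emph{determinant round} replaces each matrix in a polynomial-size list of integer matrices by its determinant. An algorithm \emph{uses $k$ rounds} if it is a composition of $k$ such rounds and constantly many deterministic logspace computations. Integer determinants and logspace functions are in logspace-uniform $\NC^2$ \cite{Ber,Cook}. For constant $k$, such an algorithm is therefore in $\NC^2$, and it can also be run in space $O(\log^2 n)$.

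We use freely that the following tasks take logarithmic space: integer multiplication, iterated addition, sorting, undirected connectivity and spanning trees \cite{Rei}, Euler tours of trees, and planar embedding \cite{AM,Rei}.

\paragraph{Kasteleyn orientations.}
Let $H$ be a connected plane graph with oriented edges. A face is \emph{odd} if it lies on the right of an odd number of edges, and \emph{even} otherwise. Reversing an edge between two different faces changes the parity of both. The orientation is \emph{Kasteleyn with root $f_0$} if all faces other than $f_0$ are odd.

Such an orientation can be computed in logspace for any root. Start from an arbitrary orientation and a spanning tree of the dual graph rooted at $f_0$. Reverse each tree edge that has an odd number of even faces below it.

Given edge weights $w$, the \emph{Kasteleyn matrix} $K$ has $K_{uv}=w_e=-K_{vu}$ for each edge $e$ oriented from $u$ to $v$, and zeros elsewhere. We write $K^{(v)}$ for $K$ with row and column $v$ removed. Let $Z_w(H)=\sum_M\prod_{e\in M}w_e$, where $M$ ranges over the perfect matchings of $H$.

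\begin{theorem}[Kasteleyn \cite{Kas}; see {\cite[Section 8.3]{LP}}]\label{thm:kas}
For a Kasteleyn orientation with root $f_0$, we have $\det K=Z_w(H)^2$. For every vertex $v$ on the boundary of $f_0$, we have $\det K^{(v)}=Z_w(H-v)^2$.
\end{theorem}

The second identity has the same proof as the first. If $f_0$ is drawn as the outer face, no cycle encloses $v$, so every alternating cycle of $H-v$ encloses an even number of vertices.

\section{Blossoms from the Kernel of a Kasteleyn Matrix}\label{sec:frame}

Throughout this section the input is a planar factor-critical graph. We first describe the object to be computed, and then show how to obtain it from one determinant round.

\subsection{Shrinking Sequences}

\begin{definition}
A \emph{shrinking sequence} of a multigraph $H$ is a list $C_1,\dots,C_s$ of disjoint edge sets with two properties.
\begin{enumerate}
\item Each $C_i$ is a cycle of odd length in $H/(C_1\cup\dots\cup C_{i-1})$. A loop counts as a cycle of length one.
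\item The graph $H/(C_1\cup\dots\cup C_s)$ has a single vertex.
\end{enumerate}
\end{definition}

Undoing the contractions in reverse order is Edmonds' blossom expansion \cite{Edm}. It looks sequential, but the state of one blossom depends only on the chain of blossoms that contain it. Following this chain requires storing a single vertex.

\begin{lemma}[Expansion]\label{lem:expand}
Given a shrinking sequence of $H$ and a vertex $r$, one can compute in logspace a perfect matching of $H-r$ that consists of exactly $(|C_i|-1)/2$ edges of each $C_i$. In particular, $H$ is factor-critical.
\end{lemma}

\subsection{Computing a Shrinking Sequence in One Round}

\begin{algorithm}[t]
\caption{Shrinking sequence of a planar factor-critical graph $H$ with $n\ge3$ vertices}\label{alg}
\begin{enumerate}
\item Embed $H$, choose a face $f_0$, and compute a Kasteleyn orientation with root $f_0$.
\item Compute an Euler tour $g_0=f_0,g_1,\dots,g_q$ of a spanning tree of the dual graph. Let $e_j$ be the edge crossed in step $j$.
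\item Let $K(t)$ be the Kasteleyn matrix with weights
\[ w_e(t)=\prod_{j:\,e_j=e}(2t+2j-1), \]
where an empty product equals $1$.
\item \textbf{Determinant round:} compute the adjugate $A(t)=\adj K(t)$ for $t=0,1,\dots,2n^2$.
\item Take the first $t$ for which $A(t)$ has no zero on its diagonal. Put $\omega_{uv}=K(t)_{uv}A(t)_{uv}$.
\item Direct each edge $uv$ from $u$ to $v$ if $\omega_{uv}>0$.
\item Compute heights $h$ on the faces such that $h(f_0)=0$ and, for every edge directed from $u$ to $v$, the face on its right is higher than the face on its left by $\omega_{uv}$.
\item Sort the faces other than $f_0$ as $f_1,\dots,f_s$ by nonincreasing height. Output $C_1,\dots,C_s$, where $C_i$ is the set of edges that have $f_i$ on their right.
\end{enumerate}
\end{algorithm}

The procedure is Algorithm~\ref{alg}. Its analysis has three parts.

\paragraph{Avoiding cancellations.}
If $v$ is not on the root face, the matchings of $H-v$ enter $\det K^{(v)}$ with different signs, and the determinant can vanish. The weights in Step~3 are designed so that, as $t$ runs through $0,-1,\dots,-q$, their signs move the root along the tour. Every vertex lies on the root face at some time. Hence none of these determinants is the zero polynomial in $t$.

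\begin{lemma}[Good weights]\label{lem:weights}
There is a $t\in\{0,\dots,2n^2\}$ such that $\det K(t)^{(v)}\neq0$ for every vertex $v$. All weights $w_e(t)$ are positive for this $t$.
\end{lemma}

\paragraph{The kernel gives a circulation.}
Multiplying the rows and columns of $K$ by the entries of a kernel vector makes all row sums zero. The resulting sign changes reverse the edges of a cut, which does not affect the parity of any face.

\begin{lemma}[Kernel circulation]\label{lem:flow}
Let $K$ be a Kasteleyn matrix with root $f_0$ and positive weights, for a connected plane graph of odd order. Suppose that $\det K^{(v)}\ne0$ for all $v$, and put $\omega_{uv}=K_{uv}(\adj K)_{uv}$. Then $\omega$ is a circulation that is nonzero on every edge. Directing the edges along $\omega$ gives a Kasteleyn orientation with root $f_0$.
\end{lemma}

\paragraph{The heights give the blossoms.}
An odd face lies on the right of at least one edge, so it has a lower neighbor. Thus the heights have no local minimum other than $f_0$. By Euler's formula, each face then creates exactly one new cycle when its turn comes.

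\begin{lemma}[Faces are blossoms]\label{lem:faces}
Let a connected plane graph have a Kasteleyn orientation with root $f_0$. Let $h$ be a function on its faces such that the right face of every edge is strictly higher than its left face. Then the sets $C_1,\dots,C_s$ of Step~8 form a shrinking sequence.
\end{lemma}

Together, the three lemmas give the main result of this section.

\begin{theorem}[Blossoms in one round]\label{thm:shrink}
Algorithm~\ref{alg} computes a shrinking sequence of any planar factor-critical graph and uses one determinant round.
\end{theorem}

\begin{corollary}\label{cor:char}
A connected plane graph is factor-critical if and only if it has a strongly connected Kasteleyn orientation.
\end{corollary}

\section{Perfect Matchings in Planar Graphs}\label{sec:pm}

Let $G$ be a planar graph with a perfect matching. One determinant round identifies the edges that lie in no perfect matching. After these are deleted, each component is matching covered. A single new vertex then makes the component factor-critical, by the following consequence of the Gallai--Edmonds theorem.

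\begin{lemma}\label{lem:apex}
Let $G$ be a planar matching covered graph and let $ab$ be an edge of $G$. Add a vertex $r$ adjacent to $a$ and $b$. The resulting graph $H$ is planar and factor-critical.
\end{lemma}

We apply Algorithm~\ref{alg} to $H$ and expand the blossoms from $r$. This produces a perfect matching of $H-r=G$.

\begin{theorem}[Perfect matching in $\NC^2$]\label{thm:pm}
There is a deterministic algorithm that uses two determinant rounds and, given a planar graph, outputs a perfect matching or correctly reports that none exists. In particular, this search problem is in $\NC^2$.
\end{theorem}

\section{Minimum-Cost Matchings, $T$-Joins and Cuts}\label{sec:cost}

\paragraph{Balancing the costs.}
Let $H$ be factor-critical with costs $c$, and let $\pi(v)$ be the minimum cost of a perfect matching of $H-v$. Following Cygan, Gabow and Sankowski \cite{CGS}, define
\[ \tilde c(uv)=c(uv)+\pi(u)+\pi(v). \]
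For each value $\tau$ of $\tilde c$, form the \emph{level graph} $H_\tau$ as follows. Contract all edges with $\tilde c<\tau$ and delete all edges with $\tilde c>\tau$. Then remove loops, and keep one edge from each parallel class.

The next lemma is a form of the balanced blossom structure of \cite{CGS}, which is also used in \cite{San}. We include a direct proof.

\begin{lemma}[Level decomposition]\label{lem:levels}
Every component of every $H_\tau$ is factor-critical. Choose any shrinking sequence for each component, and concatenate these sequences in order of increasing $\tau$. The result is a shrinking sequence of $H$. For every vertex $r$, Lemma~\ref{lem:expand} turns it into a minimum-cost perfect matching of $H-r$.
\end{lemma}

The level graphs are minors of $H$, so they are planar when $H$ is. Algorithm~\ref{alg} can therefore process all of them in the same round.

\begin{theorem}[Minimum-cost perfect matching in $\NC^2$]\label{thm:cost}
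There is a deterministic algorithm that uses three determinant rounds and, given a planar graph with unary integer costs, outputs a minimum-cost perfect matching or correctly reports that none exists. In particular, this problem is in $\NC^2$.
\end{theorem}

\paragraph{Joins and cuts.}
A \emph{$T$-join} is an edge set whose vertices of odd degree are exactly those in $T$. The classical planar reductions \cite{Fis,Had} run in logspace, which gives the following.

\begin{corollary}\label{cor:cut}
In planar graphs with unary integer weights, a minimum-weight $T$-join (if one exists) and a maximum-weight cut can be computed in $\NC^2$. So can a ground state of a planar Ising model with unary integer couplings and no external field.
\end{corollary}

\paragraph{Hardness.}
Weighted planar matching was connected to $\NL$ by Kulkarni \cite{Kul}. We give a short proof of the statement that we use.

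\begin{proposition}\label{prop:hard}
It is $\NL$-hard under logspace reductions to decide whether a planar graph with costs in $\{0,1,2\}$ has a perfect matching of cost at most a given bound.
\end{proposition}

\section{Conclusion}

We have shown that perfect matchings of planar graphs, including those of minimum unary cost, can be constructed within the depth of a determinant computation. We have not tried to optimize the number of processors. Several questions remain.

\begin{itemize}
\item Is construction in $\NC^2$ for graphs of bounded genus? On a surface, the kernel circulation need not come from a height function.
\item Can a strongly connected Kasteleyn orientation be found without determinants? By Lemma~\ref{lem:faces}, this would give a purely combinatorial parallel algorithm for planar factor-critical graphs.
\item Can the problem be placed in $\mathsf{SPL}$, as it can for bipartite planar graphs \cite{DKR}?
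\end{itemize}

\appendix

\section{Extended Related Work}\label{app:related}

\paragraph{Derandomizing parallel matching.}
Deterministic algorithms with quasi-polynomially many processors are known for bipartite graphs \cite{FGT} and for general graphs \cite{ST}. The bipartite case has recently been placed in $\NC$ \cite{CGGRT}. Anari and Vazirani \cite{AV2} reduce search to weighted decision in general graphs, with polylogarithmically many rounds of queries. Mahajan and Varadarajan \cite{MV} introduced the use of planar counting for search, and \cite{AV} builds on their method. To our knowledge, no earlier deterministic algorithm for arbitrary planar graphs has polynomial size and depth $O(\log^2 n)$.

\paragraph{Kernel vectors and face heights.}
Representing a planar circulation by heights on the faces is classical, and it is the basis of \cite{MN}. For bipartite graphs, Kenyon and Sheffield \cite{KS} rescale a Kasteleyn matrix by kernel vectors and integrate the resulting flow on the dual graph, in order to relate matchings to spanning trees. The Coulomb gauges of \cite{KLRR} develop this construction. Lemma~\ref{lem:flow} is its skew-symmetric counterpart. The new step is Lemma~\ref{lem:faces}, which extracts blossoms from the heights. Lemma~\ref{lem:weights} follows a familiar principle of identity testing (see \cite{SY}): restrict several polynomials to one low-degree curve that meets a nonzero point of each.

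\paragraph{Factor-critical graphs.}
The equivalence between factor-criticality and the existence of a shrinking sequence is a form of Lov\'asz's odd ear decomposition theorem \cite[Chapter 5]{LP}. Sankowski \cite{San} uses the balanced duals of \cite{CGS} inside each phase of his algorithm. They reveal the blossoms that the costs distinguish, but give no information when all costs are equal. Algorithm~\ref{alg} handles exactly that case.

\section{Computing the Blossoms: Analysis of Algorithm~\ref{alg}}\label{app:frame}

\subsection{Proof of Lemma~\ref{lem:expand}}

\begin{proof}
Call the components of $(V(H),C_1\cup\dots\cup C_i)$ the \emph{$i$-nodes}. We define edge sets $M_s\subseteq M_{s-1}\subseteq\dots\subseteq M_0$ with the following invariant. The $i$-node containing $r$ contains no endpoint of an edge of $M_i$, and every other $i$-node contains exactly one. The \emph{base} of an $i$-node is $r$ in the first case, and that endpoint in the second.

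Start with $M_s=\emptyset$. Given $M_i$, let $B$ be the $i$-node formed by contracting $C_i$. Walk once around $C_i$, starting from the $(i-1)$-node that contains the base of $B$. Let $N_i$ consist of the edges in even positions. Since $|C_i|$ is odd, $N_i$ does not depend on the direction of the walk and has $(|C_i|-1)/2$ edges. It covers each $(i-1)$-node on $C_i$ exactly once, except for the starting node, which it avoids. Hence $M_{i-1}=M_i\cup N_i$ satisfies the invariant. For $i=0$, the invariant says that $M_0$ is a perfect matching of $H-r$.

It remains to bound the space. A table of the $i$-nodes for all $i$ is computable in logspace by undirected connectivity. For a vertex $x$, let $b_i(x)$ be the base of the $i$-node containing $x$, so that $b_s(x)=r$. We obtain $b_{i-1}(x)$ from $b_i(x)$ as follows.
\begin{itemize}
\item If $x$ and $b_i(x)$ lie in the same $(i-1)$-node, then $b_{i-1}(x)=b_i(x)$.
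\item Otherwise $x$ lies in the node formed by $C_i$, whose base is $b_i(x)$. A walk around $C_i$ finds the edge of $N_i$ that covers the $(i-1)$-node of $x$. Its endpoint in that node is $b_{i-1}(x)$.
\end{itemize}
This iteration stores a constant number of indices. To output $N_i$, take an endpoint $x$ of an edge of $C_i$, compute $b_i(x)$, and walk around $C_i$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:weights}}

\begin{proof}
The weights are positive for $t\ge0$. The tour crosses each edge at most twice, so $P_v(t)=\det K(t)^{(v)}$ is a polynomial of degree at most $2(n-1)$. We show that $P_v$ is not identically zero.

First, the root $f_0$ is even in the orientation of Step~1. Indeed, every edge has exactly one face on its right, so the number of odd faces is congruent to $|E|$ modulo $2$. By Euler's formula there are $|E|-n+1$ faces other than $f_0$, and all of them are odd. Since $n$ is odd, this number is already congruent to $|E|$.

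Reverse the edges $e_1,\dots,e_i$ one after another, and call the resulting orientation $D_i$. The $j$th reversal changes the parities of $g_{j-1}$ and $g_j$. By induction, $g_i$ is the only even face of $D_i$. So $D_i$ is Kasteleyn with root $g_i$.

At $t=-i$, the factor $2t+2j-1$ is nonzero, and it is negative exactly when $j\le i$. Thus $w_e(-i)<0$ exactly when $e$ has been reversed an odd number of times. It follows that $K(-i)$ is the Kasteleyn matrix of $D_i$ with the positive weights $w'_e=|w_e(-i)|$.

Given $v$, choose $i$ such that $v$ lies on the boundary of $g_i$. This is possible because the tour visits every face. Theorem~\ref{thm:kas} gives
\[ P_v(-i)=Z_{w'}(H-v)^2, \]
which is positive because $H$ is factor-critical. Therefore $\prod_vP_v$ is a nonzero polynomial of degree at most $2n(n-1)$. It cannot vanish at all of $0,1,\dots,2n^2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:flow}}

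\begin{proof}
A skew-symmetric matrix of odd order is singular. Since $\det K^{(v)}\ne0$, the rank of $K$ is $n-1$. Let $\psi$ span its kernel, which is also the kernel of $K^{\top}=-K$. The matrix $A=\adj K$ satisfies $KA=AK=0$, so $A=\gamma\psi\psi^{\top}$ for a real number $\gamma$.

Each diagonal entry $A_{vv}=\det K^{(v)}$ is nonzero and is the square of a Pfaffian. Hence $\gamma>0$, and $\psi_v\ne0$ for all $v$. We conclude that
\[ \omega_{uv}=\gamma\,\psi_uK_{uv}\psi_v \]
is skew-symmetric and nonzero on every edge. It is a circulation because $\sum_v\omega_{uv}=\gamma\psi_u(K\psi)_u=0$.

The weights are positive, so the new orientation differs from the old one exactly on the cut between $\{v:\psi_v>0\}$ and $\{v:\psi_v<0\}$. Traverse the boundary walk of a face $f$ with $f$ on the right. The parity of $f$ is the parity of the number of steps that agree with the orientation. This closed walk crosses the cut an even number of times, so the parity of $f$ does not change.
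\end{proof}

\subsection{Proof of Lemma~\ref{lem:faces}}

\begin{proof}
Let the graph be $H=(V,E)$. Each $|C_i|$ is odd, so every face $f_i$ with $i\ge1$ has a strictly lower neighbor. Hence $f_0$ is the unique lowest face, and it lies on the right of no edge. The sets $C_i$ therefore partition $E$. Since $H$ is connected, the second property of a shrinking sequence holds.

Put $E_i=C_1\cup\dots\cup C_i$. If $f_j$ is on the left of an edge, then the right face of that edge is strictly higher and so comes earlier in the order. Thus $E_i$ is exactly the set of edges incident with at least one of $f_1,\dots,f_i$.

We count the faces of the plane subgraph $(V,E_i)$. They correspond to the components of the dual graph of $H$ restricted to the edges outside $E_i$. In this restriction, $f_1,\dots,f_i$ are isolated. Each face $f_j$ with $j>i$ is joined by an edge of $C_j$, which is outside $E_i$, to a strictly lower face. That face is $f_0$ or some $f_{j'}$ with $j'>j$. So all remaining faces lie in the component of $f_0$, and $(V,E_i)$ has exactly $i+1$ faces.

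By Euler's formula, the cycle rank of $(V,E_i)$ is $i$. Here the cycle rank is the number of edges, minus the number of vertices, plus the number of components. It is additive under contraction, so the edge set $C_i$ has cycle rank $i-(i-1)=1$ in $H/E_{i-1}$.

Now consider the boundary of $f_i$, which is a single closed walk because $H$ is connected. No edge has the same face on both sides, so this walk uses each edge of $C_i$ exactly once. Its other edges have $f_i$ on their left, so they belong to $E_{i-1}$. Consequently $C_i$ is a closed trail in $H/E_{i-1}$. A closed trail is a union of edge-disjoint cycles, and two such cycles would give cycle rank at least two. Hence $C_i$ is a single cycle, and its length is odd.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:shrink} and Corollary~\ref{cor:char}}

\begin{proof}[Proof of Theorem~\ref{thm:shrink}]
Step~5 finds a value of $t$ by Lemma~\ref{lem:weights}. By Lemma~\ref{lem:flow}, Step~6 gives a Kasteleyn orientation carrying a strictly positive circulation.

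For Step~7, define $h$ by adding the signed values of $\omega$ along the dual spanning tree. Every cycle of the dual graph corresponds to a cut of $H$, and the net flow across a cut is zero. So the required height difference also holds on the edges outside the tree. Lemma~\ref{lem:faces} now shows that the output is a shrinking sequence.

The weights have $O(\log n)$ bits, and Step~4 asks for polynomially many cofactors. All other steps consist of the logspace operations listed in Section~2.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
The one-vertex graph is trivial. For a larger factor-critical graph, the orientation of Step~6 is Kasteleyn and carries a positive circulation. It is therefore strongly connected.

Conversely, in a strongly connected orientation every edge lies on a directed cycle. The sum of these cycles is a positive circulation, which defines heights as above. If the orientation is Kasteleyn, Lemmas~\ref{lem:faces} and~\ref{lem:expand} show that the graph is factor-critical.
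\end{proof}

\section{Perfect Matchings in Planar Graphs}\label{app:pm}

\subsection{Proof of Lemma~\ref{lem:apex}}

We use the following part of the Gallai--Edmonds theorem \cite[Theorem 3.2.1]{LP}. Suppose that the maximum matchings of $H$ miss exactly one vertex. Let $D$ be the set of vertices missed by some maximum matching, and let $S$ be the set of their neighbors outside $D$. Then $H[D]$ has exactly $|S|+1$ components, all of odd order.

\begin{proof}
The vertex $r$ can be drawn next to the edge $ab$, so $H$ is planar. Take a perfect matching of $G$ that contains $ab$. It misses only $r$ in $H$. Replacing $ab$ by $rb$ or by $ra$ gives matchings that miss only $a$ or only $b$. Thus $r,a,b$ belong to $D$. They form a triangle, so they lie in one component $D_0$ of $H[D]$.

The other $|S|$ components of $H[D]$ are odd components of $G-S$. Every perfect matching of $G$ must therefore match all of $S$ into them. Since every edge of $G$ lies in a perfect matching, no edge joins $D_0-r$ to $S$. But $D_0$ has no neighbors outside $D_0\cup S$. As $G$ is connected and $D_0-r$ is nonempty, we get $D_0=V(H)$. Hence $H$ is factor-critical.
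\end{proof}

\subsection{Proof of Theorem~\ref{thm:pm}}

\begin{proof}
Treat the components of the input separately, and give each a Kasteleyn orientation with unit weights. In the first round, compute $\det K$. For every edge $e$, also compute the determinant with $w_e$ set to zero.

By Theorem~\ref{thm:kas}, the component has a perfect matching if and only if $\det K\neq0$. The edge $e$ lies in one if and only if the two determinants differ. If some component has no perfect matching, report this. Otherwise delete all edges that lie in no perfect matching. This preserves the set of perfect matchings and leaves matching covered components.

For each of these components $G'$, form $H=G'+r$ as in Lemma~\ref{lem:apex}. In the second round, apply Algorithm~\ref{alg} to all graphs $H$ in parallel. Lemma~\ref{lem:expand} gives a perfect matching of each $H-r=G'$. Output their union.
\end{proof}

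\section{Minimum-Cost Matchings, $T$-Joins and Cuts}\label{app:cost}

\subsection{Proof of Lemma~\ref{lem:levels}}

Call a loopless multigraph with edge costs \emph{balanced with value $\Pi$} if, for every vertex $v$, there is a matching that misses only $v$, and the minimum cost of such a matching is $\Pi$. We call these minimum-cost matchings \emph{optimal}.

We will use one exchange argument twice. Suppose that two optimal matchings miss different vertices, and swap their edges along the path of their symmetric difference. Each resulting matching misses one vertex, so it costs at least $\Pi$. The two costs sum to $2\Pi$. Hence both matchings are optimal.

\begin{lemma}\label{lem:step}
Let $H$ be balanced with value $\Pi$ and have more than one vertex. Let $\tau$ be its smallest edge cost. Then $H$ has an odd cycle $C$ all of whose edges cost $\tau$, such that $H/C$, with loops removed, is balanced with value $\Pi-\tau(|C|-1)/2$.
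\end{lemma}

\begin{proof}
Write $c$ for the costs. Take an edge $uv$ of cost $\tau$, and optimal matchings $M_u$ and $M_v$ missing $u$ and $v$. Their symmetric difference contains a path of even length from $u$ to $v$. Together with $uv$, this path forms an odd cycle $C$.

For $a\in V(C)$, let $N_a$ be the perfect matching of the path $C-a$. Then $M_u=R\cup N_u$, where $R$ is a perfect matching of $H-V(C)$. Put $m=\Pi-c(R)$. Since $R\cup N_a$ misses only $a$, we have $c(N_a)\ge m$. Equality holds for $a=u$, and by the exchange argument also for $a=v$.

For each edge $ab$ of $C$, the sets $N_a$, $N_b$ and $\{ab\}$ partition $C$. Therefore
\[ c(ab)=c(C)-c(N_a)-c(N_b)\le c(C)-2m=c(uv)=\tau. \]
So all edges of $C$ cost $\tau$. It follows that $m=\tau(|C|-1)/2$ and that every $R\cup N_a$ is optimal.

A matching of $H/C$ that misses one vertex extends, by a suitable $N_a$, to a matching of $H$ that misses one vertex. Its cost is thus at least $\Pi-m$. For the contracted vertex, $R$ attains this bound.

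Finally, let $x\notin V(C)$ and let $M_x$ be an optimal matching missing $x$. Follow the path of $M_x\triangle M_u$ from $x$ until it first reaches a vertex $a$ of $C$, and call this subpath $Q$. No edge of $M_u$ leaves $V(C)$. So the last edge of $Q$ is in $M_x$, and the edges of $Q$ from $M_u$ are in $R$. Hence $Q$ is the whole path in $M_x\triangle(R\cup N_a)$. By the exchange argument, $(R\triangle Q)\cup N_a$ is optimal. Thus $R\triangle Q$ is a matching of $H/C$ that misses only $x$ and costs $\Pi-m$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:levels}]
Put $\Pi=\sum_v\pi(v)$. Every perfect matching $M$ of $H-v$ satisfies
\begin{equation}\label{eq:shift}
\tilde c(M)=c(M)-\pi(v)+\Pi .
\end{equation}
So $H$ with costs $\tilde c$ is balanced with value $\Pi$. Apply Lemma~\ref{lem:step} repeatedly until one vertex remains. This gives a shrinking sequence in which each cycle consists of cheapest non-loop edges of the current graph. In particular, the edge costs are nondecreasing along the sequence.

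Fix $\tau$. After the cycles with edge cost below $\tau$ have been contracted, every edge of cost below $\tau$ has been contracted or has become a loop. The current vertices are therefore the vertices of $H_\tau$. For the same reason, the cycles with edge cost $\tau$ contract each component of $H_\tau$ to one vertex. By Lemma~\ref{lem:expand}, each component is factor-critical. Removing parallel edges does not affect this property.

Let $n_\tau$ be the number of vertices of $H_\tau$ minus its number of components. Contracting a cycle $C$ lowers the number of vertices by $|C|-1$. The graph with one vertex has value zero, so Lemma~\ref{lem:step} gives
\[ \Pi=\frac12\sum_\tau\tau\,n_\tau . \]

Now choose arbitrary shrinking sequences for the components of the level graphs, and concatenate them by increasing $\tau$. By induction on $\tau$, the sequences below level $\tau$ produce exactly the vertices of $H_\tau$. Since $H$ is connected, the concatenation is a shrinking sequence of $H$. Its cycles at level $\tau$ again satisfy $\sum_C(|C|-1)=n_\tau$.

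The matching $M$ given by Lemma~\ref{lem:expand} thus has $n_\tau/2$ edges of cost $\tau$ for each $\tau$. Hence $\tilde c(M)=\Pi$, and \eqref{eq:shift} gives $c(M)=\pi(r)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cost}}

\begin{proof}
Adding a constant to all costs does not change the optimal perfect matchings. We may therefore assume that the costs lie in $\{0,\dots,W\}$, with $W$ polynomial in the input length.

The first round is the one from Theorem~\ref{thm:pm}. It reduces the problem to finding a minimum-cost perfect matching of $H-r$ in planar factor-critical graphs $H$. We give cost zero to the two edges at $r$.

The second round computes $\pi$. Let $H$ have $n$ vertices and edge set $E$. Put $L=|E|+1$ and $w_e=2^{L(W-c(e))}$. For each vertex $v$, choose a Kasteleyn orientation whose root is incident with $v$, and compute $\det K^{(v)}=Z_w(H-v)^2$. Write $\mu_v=W(n-1)/2-\pi(v)$. The heaviest perfect matching of $H-v$ has weight $2^{L\mu_v}$, and there are at most $2^{|E|}$ matchings. Consequently,
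\[ 2^{2L\mu_v}\le\det K^{(v)}<2^{2L(\mu_v+1)} . \]
So $\pi(v)$ can be read from the bit length of this determinant. All numbers involved have polynomially many bits.

The level graphs are now computable in logspace. Their components are simple and planar, and they are factor-critical by Lemma~\ref{lem:levels}. In the third round, apply Algorithm~\ref{alg} to all components with more than one vertex. Concatenate the sequences by increasing level and expand from $r$. The resulting matching has minimum cost by Lemma~\ref{lem:levels}.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:cut}}

\begin{proof}
We treat $T$-joins in planar multigraphs. Loops do not affect parities, so we select those of negative weight and remove all loops. An isolated vertex in $T$ makes the instance infeasible, and other isolated vertices can be removed.

Replace each vertex by a path of zero-weight edges, with one path vertex for each incident edge, in cyclic order. If the original vertex was in $T$, put one path vertex in $T$. This preserves planarity and gives a weight-preserving bijection between the joins. All degrees are now at most three.

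Next, replace each vertex $v$ of degree $d$ by a zero-weight clique on the $d$ ends of its edges. Add one further clique vertex if needed to make the size of the clique odd exactly when $v\in T$. The clique has at most four vertices, of which at most three have outside edges, so the graph stays planar. A set of outside edges extends to a perfect matching exactly when it leaves an even number of vertices in every clique. This holds exactly when it is a $T$-join. Theorem~\ref{thm:cost} now applies.

The cuts of a connected plane graph are the $\emptyset$-joins of its dual. A maximum cut is therefore a minimum $\emptyset$-join of the dual with negated weights. Its two sides are recovered by computing parities along a spanning tree. Finally, minimizing $-\sum_{uv}J_{uv}\sigma_u\sigma_v$ over $\sigma\in\{\pm1\}^V$ is the maximum cut problem with weights $-J$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:hard}}

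\begin{proof}
We reduce from reachability from $x$ to $y$ in a digraph on $\{1,\dots,q\}$. Consider a token that starts in row $x$ of $q$ rows, and programs with two kinds of steps. A \emph{swap} exchanges two adjacent rows, carrying the token along. A \emph{move} allows the token, if it is in a specified row, to pass to a specified adjacent row.

Simulate each arc by swaps that make its two rows adjacent, one move, and the reverse swaps. Repeat the list of all arcs $q$ times. The token can finish in row $y$ if and only if $y$ is reachable from $x$. Let $m$ be the number of steps.

For each row $i$ and column $j\in\{0,\dots,m\}$, create an edge $a_{i,j}b_{i,j}$ of cost $0$. For each step $j\ge1$ and each row $i$, add the edge $b_{i,j-1}a_{i,j}$ of cost $2$. If step $j$ is a move from $i$ to $i'$, also add $b_{i,j-1}a_{i',j}$ of cost $2$. If it is a swap, subdivide the edges of its two rows into halves of cost $1$, and join the two midpoints by an edge of cost $0$. Delete $a_{x,0}$ and $b_{y,m}$. The graph is planar and computable in logspace.

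An odd number of vertices lies before each step. So a perfect matching matches an odd number of the vertices $b_{i,j-1}$ into step $j$. Also, if one midpoint uses an edge of cost $1$, so does the other. Each step therefore costs at least $2$.

A step costs exactly $2$ in only two cases. Either it uses a single edge of cost $2$, or one midpoint is matched backward and the other forward, which carries the token across the swap. If every step costs $2$, exactly one vertex $a_{i,j}$ in each column $j\geq1$ is matched backward. For $j<m$, the vertex $b_{i,j}$ in the same row is then matched forward. The deleted vertices force this trajectory to start in row $x$ and end in row $y$.

Conversely, every run of the token from $x$ to $y$ gives such a matching. Hence a perfect matching of cost at most $2m$ exists if and only if $y$ is reachable from $x$.
\end{proof}

\end{document}
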